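\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\hypersetup{colorlinks=true, citecolor=blue, linkcolor=blue, urlcolor=blue}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{STRAT}{Instability Stratification}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\mf}{\mathfrak}
\newcommand{\IH}{I\!H}
\newcommand{\IC}{IC}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\git}{/\!\!/}
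\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}

\calclayout

\title[The intersection form on moduli of $G$-Higgs bundles]{Vanishing of the intersection form on moduli spaces of $G$-Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the moduli space of semistable $G$-Higgs bundles on a curve of genus $g\ge 2$, for an arbitrary complex semisimple group $G$ of rank $r\ge1$. We prove that its intersection form vanishes, i.e., that the map from compactly supported intersection cohomology to intersection cohomology is zero. For $\PGL_n$ in coprime degree this was conjectured by Hausel and Rodriguez-Villegas and proved by Heinloth. As an application, we show that the decomposition theorem for the Hitchin fibration has no summand supported at the origin. The proof passes to the character variety $X$, where we show that $\IH^k(X)$ has weights at least $2k-\dim X+2(g-1)r$. This bound also holds for a punctured curve with prescribed local monodromy, without any genericity assumption.
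\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On the moduli space of stable rank $2$ Higgs bundles with fixed determinant of odd degree, over a curve of genus at least $2$, all intersection numbers of compact cycles are zero. This was proved by Hausel \cite{Hausel}, as the topological part of a prediction about $L^2$ harmonic forms that comes from $S$-duality; see \cite{Hausel-S}. Hausel and Rodriguez-Villegas later conjectured the same vanishing for $\PGL_n$-Higgs bundles of degree coprime to $n$ \cite[Conjecture~4.5.1]{HRV}, and Heinloth proved their conjecture \cite{Heinloth}. His theorem extends to $\PGL_n$-Higgs bundles of any degree, in intersection cohomology, by the degree-independence results of \cite{KK,MM}.

Heinloth's proof describes the components of the nilpotent cone in terms of chains of vector bundles, and deforms them into Hitchin fibers over reducible spectral curves. These tools are particular to type $A$. For groups of other types the moduli spaces contain strictly semistable points and are singular, and to our knowledge the vanishing has remained open. Here we prove it for all semisimple groups and all topological types.

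Throughout the introduction, $C$ is a smooth projective complex curve of genus $g\ge2$, and $G$ is a connected complex semisimple group of rank $r\ge 1$. Let $M_{\Dol}(C,G)$ be the moduli space of semistable $G$-Higgs bundles on $C$. We write $\IH^*$ and $\IH^*_c$ for intersection cohomology with closed and compact supports. All cohomology has rational coefficients.

\begin{theorem}\label{thm:main}
The forgetful map
\[
\IH^*_c(M_{\Dol}(C,G))\longrightarrow \IH^*(M_{\Dol}(C,G))
\]
is zero. Equivalently, the intersection form on $\IH_c^*(M_{\Dol}(C,G))$ vanishes identically.
\end{theorem}

This statement is topological, so nonabelian Hodge theory allows us to prove it on the character variety, where the weight filtration is nontrivial. Consider the map
\begin{equation}\label{eq:mu}
\mu\colon G^{2g}\to G,\qquad (a_1,b_1,\dots,a_g,b_g)\longmapsto \prod_{i=1}^g a_ib_ia_i^{-1}b_i^{-1}.
\end{equation}
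A tuple in $G^{2g}$ is \emph{irreducible} if no proper parabolic subgroup contains all of its entries. For a conjugacy class $\cC\subset G$, let $X(G,\cC)$ be the closure in $G^{2g}\git G$ of the image of the irreducible tuples in $\mu^{-1}(\cC)$. It has pure dimension
\begin{equation}\label{eq:d}
d=(2g-2)\dim G+\dim\cC .
\end{equation}
When $\cC=\{z\}$ is central, $X(G,\cC)$ is all of $\mu^{-1}(z)\git G$; see Lemma~\ref{lem:dense}. In particular, $X(G,\{1\})$ is the character variety $\Hom(\pi_1(C),G)\git G$. We obtain Theorem~\ref{thm:main} from the following estimate.

\begin{theorem}\label{thm:weights}
Let $\cC\subset G$ be any conjugacy class, and let $X=X(G,\cC)$. For every $k$,
\begin{enumerate}
\item the weights of $\IH^k_c(X)$ are at most $2k-d-2(g-1)r$, and
\item the weights of $\IH^k(X)$ are at least $2k-d+2(g-1)r$.
\end{enumerate}
\end{theorem}

\noindent The proof has three steps. We add a flag at the puncture and bound the weights of the resulting representation space by cutting it into cells. We then show, by induction over Levi subgroups, that the bound persists when the unstable points are removed. Finally, we find $\IH_c^*(X)$ as a summand in the compactly supported cohomology of the quotient of the semistable locus.

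Several ingredients come from earlier work. Weights on the character variety were used to prove the vanishing in rank $2$ by Hausel and Rodriguez-Villegas \cite[Theorem~1.1.7]{HRV}. Our first step adapts Mellit's cell decomposition of generic $\GL_n$-character varieties \cite{Mellit}, which is a decomposition of Deodhar type \cite{Deodhar}. Versions for general $G$, again with generic local monodromy, are due to de Amorin and Su; see \cite[\S1.4]{Su}. Adding a flag and then applying Springer theory is also a known device \cite{Mellit,HMMS,Su}. The trivial local monodromy of a closed curve is never generic, and the second step is what lets us reach it.

For the application to the Hitchin fibration, let $h\colon M_{\Dol}(C,G)\to \mathcal A$ be the Hitchin morphism, and let $\Lambda=h^{-1}(0)$ be the nilpotent cone.

\begin{corollary}\label{cor:supports}
The complex $Rh_*\IC_{M_{\Dol}(C,G)}$ has no nonzero direct summand with finite support. Hence each of its perverse cohomology sheaves is the intermediate extension of its restriction to $\mathcal A\smallsetminus\{0\}$. Moreover, the restriction map $\IH^*(M_{\Dol}(C,G))\to \IH^*(M_{\Dol}(C,G)\smallsetminus\Lambda)$ is injective.
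\end{corollary}

\noindent The link between the intersection form and summands at the origin is an observation of Hausel; see the introduction to \cite{Heinloth}. On the Betti side we also get the following.

\begin{corollary}\label{cor:betti}
For every conjugacy class $\cC$, the forgetful map $\IH^*_c(X(G,\cC))\to \IH^*(X(G,\cC))$ is zero, and $W_k\IH^k(X(G,\cC))=0$ for $k>d-2(g-1)r$.
\end{corollary}

\begin{remark}
The bounds in Theorem~\ref{thm:weights} are attained when $G=\SL_n$ and $\cC=\{\zeta\}$, with $\zeta$ a generator of the center. Indeed, Earl and Kirwan \cite[Theorem~2]{EK} find a nonzero class of degree $2n(n-1)(g-1)=d-2(g-1)r$ in the Pontryagin ring of the moduli space of stable bundles, which is the unitary locus in $X$. This class is the restriction of a characteristic class of the algebraic $\PGL_n$-torsor $\mu^{-1}(\zeta)\to X$, and the weight of such a class equals its degree. In genus $1$ the same $X$ is a point, so the vanishing requires $g\ge2$.
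\end{remark}

\begin{remark}
Corollary~\ref{cor:betti} implies the vanishing of the forgetful map for the character variety of $C$ with values in any nontrivial connected reductive group $H$. That variety is a finite quotient of the product of the character variety of $H^{\der}$ with the torus $(Z(H)^\circ)^{2g}$, and the forgetful map of a nontrivial torus is zero.

Our results are topological. We do not prove the vanishing of $L^2$ harmonic forms, and we do not determine the positive-dimensional supports of $Rh_*\IC$. For the latter when $G=\GL_n$, see \cite{dCHM,MM}.
\end{remark}

\section{Character varieties and weights}\label{sec:prelim}

In this section, we collect two standard facts about the map $\mu$. We then introduce the numerical invariant that carries our weight estimates.

From here through \S\ref{sec:semistable}, the group $G$ is any connected reductive group over $\CC$. This generality is needed for induction. We fix a Borel subgroup $B=TU$ and put
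\[
r:=\dim T,\qquad \nu:=\dim U .
\]
The map $\mu$ is defined by \eqref{eq:mu}. Varieties need not be irreducible.

\subsection{The commutator map}
Choose a nondegenerate invariant symmetric form on $\mf g$, and identify all tangent spaces of $G$ with $\mf g$ by left translation. For $x\in G^{2g}$, let $\mf z(x)\subset\mf g$ be the common centralizer of the entries of $x$. The following computation goes back to Goldman \cite{Goldman}.

\begin{lemma}\label{lem:differential}
The image of $d\mu_x\colon \mf g^{2g}\to\mf g$ is $\mf z(x)^\perp$. Hence the cokernel of the induced map $\mf g^{2g}\to \mf g/\mf u$ is dual to $\mf z(x)\cap\mf b$.
\end{lemma}

\begin{proof}
The differential of a single commutator at $(a,b)$ is
\begin{equation}\label{eq:dcomm}
(\xi,\eta)\longmapsto \Ad(ba)\big(\Ad(b^{-1})-1\big)\xi+\Ad(b)\big(\Ad(a)-1\big)\eta .
\end{equation}
A vector $v$ is orthogonal to its image if and only if $a$ fixes $\Ad(b^{-1})v$ and $b$ fixes $\Ad(a^{-1}b^{-1})v$. This happens if and only if $a$ and $b$ both fix $v$. The contribution of the $i$th pair to $d\mu_x$ is \eqref{eq:dcomm} followed by $\Ad$ of a word in the later pairs, so the first claim follows by descending induction on $i$. The second follows because $\mf u^\perp=\mf b$.
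\end{proof}

By \cite{Richardson}, the irreducible tuples are exactly the stable points for the conjugation action of $G/Z(G)$ on $G^{2g}$. They therefore form an open set, and $\mf z(x)$ is the center of $\mf g$ for each of them. By Lemma~\ref{lem:differential}, the map $\mu\colon G^{2g}\to G^{\der}$ is smooth on this open set. For semisimple $G$ this gives \eqref{eq:d}. The next lemma is also well known, cf.~\cite{Li}, and we include a short proof.

\begin{lemma}\label{lem:dense}
Let $g\ge2$ and $z\in Z(G)$. Then $R_G:=\mu^{-1}(z)$ is empty or of pure dimension $e(G):=(2g-1)\dim G+\dim Z(G)$, and the irreducible tuples are dense in it.
\end{lemma}

\begin{proof}
Since $\mu$ takes values in $G^{\der}$, every component of $R_G$ has dimension at least $e(G)$, with equality if it contains an irreducible tuple. So it is enough to show that the reducible tuples in $R_G$ have dimension less than $e(G)$. We use induction on $\dim G$.

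Let $P=LN$ be a maximal proper parabolic subgroup. Then $R_P:=R_G\cap P^{2g}$ is closed in $R_L\times N^{2g}$. Each component of $R_L$ is stable under multiplying $a_g$ by $Z(L)^\circ$, so it contains a tuple $y$ for which $\Ad(a_g)-1$ is invertible on $\mf n$. By \eqref{eq:dcomm}, the map $\mu$ is not constant on $yN^{2g}$. Thus $R_P$ contains no component of $R_L\times N^{2g}$, and
\[
\dim (G\cdot R_P)\le \dim N+e(L)+2g\dim N-1=e(G)-(2g-3)\dim N<e(G).
\]
Here we used $\dim G=\dim L+2\dim N$ and $\dim Z(L)=\dim Z(G)+1$. Finitely many sets $G\cdot R_P$ cover the reducible tuples, and the lemma follows.
\end{proof}

\subsection{A numerical invariant}

\begin{definition}
For a finite-dimensional graded mixed Hodge structure $H^*$, set
\[
\kappa(H^*):=\min\big\{\,k-\tfrac w2 \;:\; \Gr^W_wH^k\ne0\,\big\},
\]
with $\kappa(0)=+\infty$. For a variety $S$, set $\kappa(S):=\kappa(H_c^*(S))$.
\end{definition}

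\noindent Thus $\kappa(S)\ge m$ means that $H^k_c(S)$ has weights at most $2(k-m)$ for all $k$. For example,
\begin{equation}\label{eq:cell}
\kappa(\AA^i\times\Gm^j)=i+j .
\end{equation}
We use the same notation for separated Deligne--Mumford stacks of finite type, whose rational cohomology is that of the coarse space. By an \emph{$\AA^m$-fibration} we mean a smooth representable morphism all of whose fibers over $\CC$-points are isomorphic to $\AA^m$.

\begin{lemma}\label{lem:kappa}
Let $S$ be a variety or a separated Deligne--Mumford stack of finite type.
\begin{enumerate}
\item If $S_0\subset S$ is closed with complement $S_1$, then
\[
\kappa(S)\ge\min\{\kappa(S_0),\kappa(S_1)\}\quad\text{and}\quad \kappa(S_1)\ge\min\{\kappa(S),\kappa(S_0)+1\}.
\]
\item If $S'\to S$ is an $\AA^m$-fibration, then $\kappa(S')=\kappa(S)+m$.
\item If $S'\to S$ is a $\Gm^m$-torsor, then $\kappa(S')=\kappa(S)+m$.
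\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by applying the exact functor $\Gr^W_w$ to
\[
H_c^{k-1}(S_0)\to H^k_c(S_1)\to H^k_c(S)\to H^k_c(S_0).
\]
For an $\AA^m$-fibration $f$, the trace map $Rf_!\QQ\to\QQ(-m)[-2m]$ is an isomorphism on stalks. Hence $H^{k+2m}_c(S')\cong H^k_c(S)(-m)$, which gives (2).

For (3), we may assume that $m=1$ and that $S$ is nonempty. Then $S'$ is the complement of the zero section in a line bundle $E\to S$. By (2) we have $\kappa(E)=\kappa(S)+1$, so $\kappa(S')\ge\kappa(S)+1$ by (1). Now choose $k$ and $w$ with $\Gr^W_wH^k_c(S)\neq0$ and $k-\frac w2=\kappa(S)$. Then $\Gr^W_wH^k_c(E)=0$, so the connecting map embeds $\Gr^W_wH^k_c(S)$ in $\Gr^W_wH^{k+1}_c(S')$. Therefore $\kappa(S')\le\kappa(S)+1$.
\end{proof}

A \emph{filtered partition} of $S$ is a partition obtained by finitely many steps, each of which cuts one piece into a closed subset and its complement. Filtered partitions pull back along morphisms. By Lemma~\ref{lem:kappa}(1), a lower bound for $\kappa$ on all pieces of a filtered partition is a lower bound for $\kappa(S)$.

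\section{Weights of representation spaces with a flag}\label{sec:cells}

For $t\in T$, we consider the closed subvariety
\[
Z=Z_{G,t}:=\mu^{-1}(tU)\subset G^{2g}.
\]
It is stable under conjugation by $B$. The quotient $[Z/B]$ parametrizes $G$-local systems on a once-punctured surface, together with a flag that is fixed by the local monodromy and has prescribed eigenvalues. In this section, we prove the following bound.

\begin{prop}\label{prop:cells}
For every connected reductive group $G$ and every $t\in T$, we have
\[
\kappa(Z_{G,t})\ge 2g\dim B-r .
\]
\end{prop}

\noindent The decomposition that we use follows \cite{Mellit}. We make no quotient at this stage, so we need no hypothesis on $t$ and no equivariance of the cells.

\subsection{Products of simple reflections}
For each simple reflection $s$, with simple root $\alpha$, fix a root homomorphism $\SL_2\to G$. Let $u_s(z)$ and $\dot s$ be the images of $\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, and put $\beta_s(z):=u_s(z)\dot s$. Then
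\begin{equation}\label{eq:rank-one}
\tau\,\beta_s(z)=\beta_s(\alpha(\tau)z)\,s(\tau)\quad (\tau\in T),\qquad\text{and}\qquad \beta_s(z)\in U_{-\alpha}B\quad (z\ne0).
\end{equation}
For $w$ in the Weyl group, let $U_w:=U\cap wU^-w^{-1}$ and $U^w:=U\cap wUw^{-1}$. These are affine spaces of dimensions $\ell(w)$ and $\nu-\ell(w)$, and multiplication gives $U_w\times U^w\cong U$. Choose a reduced word $w=s_1\cdots s_l$ and set $\dot w=\dot s_1\cdots\dot s_l$. Then
\begin{equation}\label{eq:reduced}
\AA^l\longrightarrow U_w\dot w,\qquad (z_1,\dots,z_l)\longmapsto\beta_{s_1}(z_1)\cdots\beta_{s_l}(z_l),
\end{equation}
is an isomorphism. For words that need not be reduced, we have the following form of Deodhar's decomposition \cite{Deodhar}.

\begin{lemma}\label{lem:deodhar}
Let $s_1,\dots,s_l$ be simple reflections, and define $\beta\colon\AA^l\to G$ by $\beta(z)=\beta_{s_1}(z_1)\cdots\beta_{s_l}(z_l)$. Then $\AA^l$ has a filtered partition into pieces $D\cong\AA^i\times\Gm^j$ such that $\beta(D)$ lies in a single double coset $BwB$, and $2i+j=l+\ell(w)$.
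\end{lemma}

\begin{proof}
We use induction on $l$, the case $l=0$ being trivial. Let $D$ be a piece with $\beta(D)\subset BwB$, and append a letter $s$ with coordinate $z$. On $D$ we may write $\beta=b\,\dot w\,u\,u_s(\gamma)$, where $b$, $u$, and $\gamma$ are morphisms from $D$ to $B$, to the unipotent radical of the parabolic subgroup $B\cup BsB$, and to $\AA^1$, respectively. This radical is normalized by $\beta_s(\gamma+z)$, so
\[
\beta\cdot\beta_s(z)\in B\,\dot w\,\beta_s(z')\,B,\qquad z':=\gamma+z .
\]
We use $z'$ in place of $z$ as the last coordinate on $D\times\AA^1$.

If $\ell(ws)>\ell(w)$, the product lies in $BwsB$ for all $z'$, and we keep $D\times\AA^1$ as one piece. If $\ell(ws)<\ell(w)$, we cut it in two. On the closed piece $D\times\{z'=0\}$ the product lies in $BwsB$. On the open piece $D\times\Gm$ it lies in $BwB$, by \eqref{eq:rank-one} and the inclusion $wU_{-\alpha}w^{-1}\subset U$. In each of the three cases, the identity $2i+j=l+\ell(w)$ is preserved.
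\end{proof}

\subsection{Proof of Proposition~\ref{prop:cells}}
The Bruhat decomposition gives a filtered partition of $Z$ into the pieces
\[
S:=\{x\in Z: a_k\in Bv_kB \text{ and } b_k\in Bw_kB \text{ for } 1\le k\le g\},
\]
indexed by $2g$-tuples in the Weyl group. Fix one, and put $\ell:=\sum_k(\ell(v_k)+\ell(w_k))$. It suffices to prove that $\kappa(S)\ge 2g\nu+(2g-1)r$.

\smallskip
\noindent\emph{Step 1: separating the unipotent factors.}
Multiplication $U\times\dot wT\times U\to BwB$ is a trivial bundle with fiber $U^w$. Let $S'$ be the variety of points of $S$ together with factorizations
\[
a_k=p_km_kp_k',\qquad b_k=q_kn_kq_k',\qquad p_k,p_k',q_k,q_k'\in U,\quad m_k\in\dot v_kT,\quad n_k\in\dot w_kT .
\]
Then $S'\to S$ is an $\AA^{2g\nu-\ell}$-fibration. We have
\[
a_kb_ka_k^{-1}b_k^{-1}=p_k\;m_k\;(p_k'q_k)\;n_k\;(q_k'p_k'^{-1})\;m_k^{-1}\;(p_k^{-1}q_k'^{-1})\;n_k^{-1}\;q_k^{-1}.
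\]
Set $q_0=1$, and define
\[
J_{4k-3}=q_{k-1}^{-1}p_k,\qquad J_{4k-2}=p_k'q_k,\qquad J_{4k-1}=q_k'p_k'^{-1},\qquad J_{4k}=p_k^{-1}q_k'^{-1}.
\]
This substitution is an automorphism of the variety $U^{4g}$: for $k=1,\dots,g$ in turn, one solves for $p_k$, $q_k'$, $p_k'$, and $q_k$, in that order. Let $(y_{4k-3},y_{4k-2},y_{4k-1},y_{4k}):=(m_k,n_k,m_k^{-1},n_k^{-1})$. The last factor $q_g^{-1}$ does not affect membership in $tU$, so $S'$ is identified with the subvariety of $T^{2g}\times U^{4g}$ defined by
\begin{equation}\label{eq:word}
J_1y_1J_2y_2\cdots J_{4g}y_{4g}\in tU .
\end{equation}
Here the factor $T^{2g}$ parametrizes the elements $m_k$ and $n_k$.

\smallskip
\noindent\emph{Step 2: reduction to a word in simple reflections.}
Let $\bar y_k$ be the class of $y_k$ in the Weyl group. Note that $\sum_k\ell(\bar y_k)=2\ell$. Write $J_1=J_1'J_1''$ with $J_1'\in U_{\bar y_1}$ and $J_1''\in U^{\bar y_1}$. Then
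\[
J_1y_1J_2=J_1'y_1\cdot(y_1^{-1}J_1''y_1)J_2,
\]
and we may use $(y_1^{-1}J_1''y_1)J_2\in U$ as a coordinate in place of $J_2$. Repeat this from left to right. The element of $U$ that emerges at the right end does not affect \eqref{eq:word}, so the coordinates $J_k''$ become free. We get
\[
S'\cong S''\times\AA^{4g\nu-2\ell},
\]
where $S''\subset T^{2g}\times\prod_k U_{\bar y_k}$ is defined by $J_1'y_1\cdots J'_{4g}y_{4g}\in tU$. By Lemma~\ref{lem:kappa}(2),
\begin{equation}\label{eq:SS}
\kappa(S)=\kappa(S'')+(4g\nu-2\ell)-(2g\nu-\ell)=\kappa(S'')+2g\nu-\ell .
\end{equation}
Now expand each $J_k'y_k$ using \eqref{eq:reduced}, and move all elements of $T$ to the right using \eqref{eq:rank-one}. This rescales the affine coordinates by units on $T^{2g}$, and yields
\[
S''\cong\{(\tau,z)\in T^{2g}\times\AA^{2\ell}:\ \beta(z)\,\psi(\tau)\in tU\}.
\]
Here $\beta$ is the map attached to a word of length $2\ell$, and $\psi\colon T^{2g}\to T$ is a morphism.

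\smallskip
\noindent\emph{Step 3: the dimensions of the cells.}
Pull back the partition of Lemma~\ref{lem:deodhar} to $S''$. A piece $D\cong\AA^i\times\Gm^j$ has empty preimage unless $\beta(D)\subset B$, in which case $2i+j=2\ell$. The preimage is then the fiber over $t$ of a morphism
\[
\AA^i\times\Gm^j\times T^{2g}\longrightarrow B\longrightarrow T .
\]
Every unit on the source is a constant times a character of $\Gm^j\times T^{2g}$. So this morphism does not depend on the factor $\AA^i$, and it is a translate of a homomorphism of tori. Its fiber is therefore a disjoint union, possibly empty, of copies of $\AA^i\times\Gm^{j'}$ with $j'\ge j+2gr-r$. Since $i+j\ge\ell$, we conclude from \eqref{eq:cell} that
\[
\kappa(S'')\ge\ell+(2g-1)r .
\]
Together with \eqref{eq:SS}, this gives $\kappa(S)\ge2g\nu+(2g-1)r$, as required. \qed

\section{Weights of the semistable locus}\label{sec:semistable}

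We would like to divide by $B$ using Lemma~\ref{lem:kappa}. This is not possible in general, because points of $Z$ can have infinite stabilizers, and then the minimum used in the proof of Lemma~\ref{lem:kappa}(3) need not exist. In this section, we show that Proposition~\ref{prop:cells} remains true after imposing a stability condition.

Let $G$ act on
\[
V:=G^{2g}\times G/B
\]
by conjugation on the first factor and translation on the second, and let $o\in G/B$ be the base point. Let $\cL$ be an ample $G$-linearized line bundle on $G/B$. Its pullback to $V$ is ample and defines a semistable locus $V^{\sst}$. This is the stability condition for filtered local systems, cf.~\cite{Simpson-noncompact}. We set
\[
Z^{\sst}=Z^{\sst}_{G,t}:=\{x\in Z_{G,t}:(x,o)\in V^{\sst}\}.
\]

\begin{prop}\label{prop:semistable}
For every connected reductive group $G$, every $t\in T$, and every $\cL$ as above,
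\[
\kappa(Z^{\sst}_{G,t})\ge 2g\dim B-r .
\]
\end{prop}

\subsection{The unstable strata}
A cocharacter $\lambda$ of $G$ determines a parabolic subgroup $P=LN$. Here $L$ is the centralizer of $\lambda$, and $\lambda$ has positive weights on $\mf n$. Let $N^-$ be the opposite unipotent radical. We use the following theorem of Kempf, Hesselink, Kirwan, and Ness; see \cite[\S\S12--13]{Kirwan}, and \cite[\S2.1]{HL} for varieties that, like $V$, are projective over an affine variety.

\begin{STRAT}
The complement $V\smallsetminus V^{\sst}$ has a filtered partition into $G$-stable strata $\Sigma$ of the following form. There are a cocharacter $\lambda$, a connected component $F$ of the fixed locus $V^\lambda$ such that $\lambda$ has nonzero weight on $\cL|_F$, and a rational character $\chi$ of $L$. Let $F^{\sst}$ be the $L$-semistable locus of $F$ for $\cL|_F\otimes\chi$, and let
\[
F^+:=\{v\in V:\ \lim_{s\to0}\lambda(s)v\text{ exists and lies in }F^{\sst}\}.
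\]
Then $F^+$ is $P$-stable, and the action map $G\times_PF^+\to\Sigma$ is an isomorphism.
\end{STRAT}

\noindent In particular, the stabilizer in $G$ of any point of $F^+$ is contained in $P$.

Fix a stratum $\Sigma$. After conjugating $\lambda$ into $T$, each component of $(G/B)^\lambda$ is the $L$-orbit of a $T$-fixed point. Conjugating further by the normalizer of $T$, we may thus assume that $\lambda$ is a cocharacter of $T$ and that
\[
F=L^{2g}\times L\cdot o\cong L^{2g}\times L/B_L,\qquad B_L:=B\cap L .
\]
This is the variety $V$ for the group $L$, and a power of $\cL|_F\otimes\chi$ is a line bundle of the kind allowed above. So $F^{\sst}$ defines an open subset $Z^{\sst}_{L,t}\subset Z_{L,t}$. Put
\[
Z_\Sigma:=\{x\in Z_{G,t}:(x,o)\in\Sigma\}.
\]

\begin{lemma}\label{lem:strata}
There is an $\AA^{2g\dim N}$-fibration $Z_\Sigma\to Z^{\sst}_{L,t}$.
\end{lemma}

\begin{proof}
The points of $V$ whose limit lies in $F$ form the set $P^{2g}\times P\cdot o$. Write $\bar x\in L^{2g}$ for the projection of $x\in P^{2g}$, and let
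\[
E:=\{x\in P^{2g}:(\bar x,o)\in F^{\sst}\}.
\]
Then $F^+\cong P\times_{P\cap B}E$, and hence $\Sigma\cong G\times_{P\cap B}E$. The fiber of $\Sigma$ over $o\in G/B$ is therefore $B\times_{P\cap B}E\cong(U\cap N^-)\times E$. Since $Z$ is $B$-stable, we obtain
\begin{equation}\label{eq:stratum}
Z_\Sigma\cong(U\cap N^-)\times(E\cap Z).
\end{equation}

We next describe $E\cap Z$. For $y\in L^{2g}$ and $n\in N^{2g}$, we have $\mu(y)^{-1}\mu(yn)\in N$. Let
\[
\varphi_y\colon N^{2g}\longrightarrow N/(N\cap U)
\]
send $n$ to the class of this element. Because $U\cap P=(U\cap L)(U\cap N)$, the tuple $yn$ lies in $E\cap Z$ if and only if $y\in Z^{\sst}_{L,t}$ and $\varphi_y(n)$ is the base point.

We claim that $\varphi_y$ is smooth for every $y\in Z^{\sst}_{L,t}$. The tuple $y$ is fixed by $\lambda$, so the map $\mf g^{2g}\to\mf g/\mf u$ induced by $d\mu_y$ respects the grading by weights of $\lambda$. Its part of positive weight is the differential of $\varphi_y$ at the identity. By Lemma~\ref{lem:differential}, the cokernel of this differential is dual to the part of negative weight in $\mf z(y)\cap\mf b$. But $\mf z(y)\cap\mf b$ is the Lie algebra of the stabilizer of the point $(y,o)\in F^+$. It is thus contained in $\mf p$ and has no negative weights. So $\varphi_y$ is smooth at the identity. Moreover, $\varphi_y$ is $\lambda$-equivariant, and $\lambda$ contracts $N^{2g}$ to the identity. The locus where $\varphi_y$ is not smooth is closed and $\lambda$-stable and omits the identity, so it is empty. This proves the claim.

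It follows that $(y,n)\mapsto(y,\varphi_y(n))$ is a fiberwise smooth morphism between smooth $Z^{\sst}_{L,t}$-schemes, and hence is smooth. By base change, $E\cap Z\to Z^{\sst}_{L,t}$ is smooth of relative dimension
\[
2g\dim N-\dim N/(N\cap U)=2g\dim N-\dim(U\cap N^-).
\]
Each fiber is a smooth variety that $\lambda$ contracts to a point, so it is an affine space \cite{BB}. The lemma now follows from \eqref{eq:stratum}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:semistable}}
We use induction on $\dim G$. If $V^{\sst}$ is empty, there is nothing to prove. Otherwise a positive power of $\cL$ has a nonzero invariant section on $V$, so the connected center of $G$ acts trivially on $\cL$. The cocharacter attached to a stratum $\Sigma$ is then not central, and $L\neq G$. By Lemmas~\ref{lem:strata} and~\ref{lem:kappa}(2) and the inductive hypothesis,
\[
\kappa(Z_\Sigma)=\kappa(Z^{\sst}_{L,t})+2g\dim N\ \ge\ 2g\dim B_L-r+2g\dim N=2g\dim B-r .
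\]
The sets $Z_\Sigma$ form a filtered partition of the closed set $Z\smallsetminus Z^{\sst}$, so the same bound holds for $\kappa(Z\smallsetminus Z^{\sst})$. It holds for $\kappa(Z)$ by Proposition~\ref{prop:cells}. The second inequality of Lemma~\ref{lem:kappa}(1) gives it for $\kappa(Z^{\sst})$. \qed

\section{The intersection form}\label{sec:proofs}

We now prove the results stated in the introduction. From here on, $G$ is semisimple. We fix a conjugacy class $\cC$, and choose $t\in T$ conjugate to the semisimple part of its elements.

\subsection{An orbifold over the character variety}
Let $\theta$ be the character by which $T$ acts on the fiber of $\cL$ at $o$. There are finitely many proper Levi subgroups $L\supset T$, and the ample line bundles span an open cone. We may therefore choose $\cL$ so that $\theta$ is nontrivial on $Z(L)^\circ$ for each such $L$.

\begin{lemma}\label{lem:stable}
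For this choice of $\cL$, every point of $V^{\sst}$ is stable.
\end{lemma}

\begin{proof}
It is enough to show that the closed orbits in $V^{\sst}$ have finite stabilizers. These stabilizers are reductive, so an infinite one contains a nontrivial torus. After conjugation, we may assume that this torus lies in $T$ and fixes a semistable point $(x,o)$. Its centralizer is a proper Levi subgroup $L\supset T$, and $x\in L^{2g}$. Then $Z(L)^\circ$ fixes $(x,o)$, and semistability forces it to act trivially on the fiber of $\cL$. This contradicts the choice of $\theta$.
\end{proof}

Let $Y:=G\cdot(Z\times\{o\})\cong G\times_BZ$, which is closed in $V$. We form its GIT quotient, together with the natural projective morphism
\[
\pi\colon\tX:=Y^{\sst}/G\longrightarrow Q:=G^{2g}\git G .
\]

\begin{prop}\label{prop:orbifold}
The variety $\tX$ has finite quotient singularities and pure dimension $n:=(2g-2)\dim G+2\nu$, and
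\[
\kappa(\tX)\ge\frac n2+(g-1)r .
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:stable}, the stack $[Y^{\sst}/G]=[Z^{\sst}/B]$ is separated and Deligne--Mumford, with coarse space $\tX$. In particular, $\mf z(x)\cap\mf b=0$ for all $x\in Z^{\sst}$. By Lemma~\ref{lem:differential}, the map $\mu$ is transverse to $tU$ at these points. So $Z^{\sst}$ is smooth of pure dimension $(2g-1)\dim G+\nu=n+\dim B$, which proves the first assertion.

The map $Z^{\sst}\to[Z^{\sst}/T]$ is a $T$-torsor, and $[Z^{\sst}/T]\to[Z^{\sst}/B]$ is an $\AA^\nu$-fibration. By Lemma~\ref{lem:kappa} and Proposition~\ref{prop:semistable},
\[
\kappa(\tX)=\kappa(Z^{\sst})-\dim B\ \ge\ (2g-1)\nu+(2g-2)r .
\]
Since $\dim G=2\nu+r$, the right side equals $\frac n2+(g-1)r$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weights}}
Let $X=X(G,\cC)$, and set $c:=\nu-\frac12\dim\cC$, so that $n=d+2c$. We normalize intersection complexes to be perverse, and regard them as pure Hodge modules \cite{Saito}.

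\begin{lemma}\label{lem:springer}
The Hodge module $\IC_X(-c)$ is a direct summand of $R\pi_*\QQ_{\tX}[n]$.
\end{lemma}

\begin{proof}
Let $Q^\circ\subset Q$ be the open set of classes of irreducible tuples. If $x$ is irreducible, then no nontrivial cocharacter has a limit at $x$, so all of $\{x\}\times G/B$ is semistable. The fiber of $\pi$ over $[x]\in Q^\circ$ is thus the quotient, by the finite stabilizer of $x$, of
\[
\{\gamma B\in G/B:\ \gamma^{-1}\mu(x)\gamma\in tU\}.
\]
This set is nonempty exactly when $\mu(x)$ lies in one of the finitely many classes $\cC'$ whose semisimple part is conjugate to $t$. It is then a finite union of Springer fibers for the connected centralizer of $t$, and has dimension $\nu-\frac12\dim\cC'$ by Steinberg's formula \cite{Steinberg}. Since $\mu$ is smooth at irreducible tuples, the locus in $Q^\circ$ where $\mu(x)\in\cC'$ has pure dimension $(2g-2)\dim G+\dim\cC'$. The dimension of this locus plus twice the dimension of the fiber is $n$. Hence $\pi$ is semismall over $Q^\circ$.

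By Proposition~\ref{prop:orbifold}, we have $\QQ_{\tX}[n]=\IC_{\tX}$. By the decomposition theorem, $K:=R\pi_*\QQ_{\tX}[n]$ is a direct sum of shifts of pure Hodge modules with strict support. By semismallness, $K|_{Q^\circ}$ is perverse, so the summands whose supports meet $Q^\circ$ are unshifted.

Let $X'$ be an irreducible component of $X$. It has dimension $d$ and meets $Q^\circ$. A summand whose support strictly contains $X'$ has no stalk cohomology in degree $-d$ at a general point of $X'$. Therefore the summand of $K$ with strict support $X'$ is the intermediate extension, from a dense open subset of $X'$, of the local system
\[
\mathcal H^{-d}(K)=R^{2c}\pi_*\QQ .
\]
The fibers of $\pi$ over this open subset have dimension $c$. So this local system is the permutation local system on their $c$-dimensional components, twisted by $(-c)$, and it has $\QQ(-c)$ as a direct summand. Hence $\IC_{X'}(-c)$ is a summand of $K$. Summing over the components of $X$ proves the lemma.
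\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
Since $\pi$ is proper, Lemma~\ref{lem:springer} shows that $\IH^k_c(X)(-c)$ is a direct summand of the mixed Hodge structure $H_c^{k+2c}(\tX)$. If $w$ is a weight of $\IH_c^k(X)$, then Proposition~\ref{prop:orbifold} gives
\[
(k+2c)-\frac{w+2c}2\ \ge\ \frac{d+2c}2+(g-1)r ,
\]
that is, $w\le2k-d-2(g-1)r$. This is (1). By Poincar\'e duality, $\IH^k(X)\cong\IH_c^{2d-k}(X)^\vee(-d)$, so the weights of $\IH^k(X)$ are at least
\[
2d-\big(2(2d-k)-d-2(g-1)r\big)=2k-d+2(g-1)r .
\]
This is (2).
\end{proof}

\subsection{Vanishing and supports}

\begin{proof}[Proof of Corollary~\ref{cor:betti}]
The forgetful map $\IH^k_c(X)\to\IH^k(X)$ is a morphism of mixed Hodge structures. Since $(g-1)r>0$, Theorem~\ref{thm:weights} says that its source and target have no weight in common. It is therefore zero. For the second assertion, note that $2k-d+2(g-1)r>k$ when $k>d-2(g-1)r$.
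\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Because $G$ is semisimple, every principal $G$-bundle on $C$ has vanishing rational characteristic classes. Nonabelian Hodge theory \cite[Theorem~9.11 and Lemma~9.14]{Simpson} thus gives a homeomorphism
\[
M_{\Dol}(C,G)\cong\Hom(\pi_1(C),G)\git G .
\]
The right side is $X(G,\{1\})$, by Lemma~\ref{lem:dense}. The intersection complex is a topological invariant \cite{GM}, so the homeomorphism identifies the two forgetful maps, and Corollary~\ref{cor:betti} shows that they vanish. The intersection form is the composite of the forgetful map with the perfect pairing between $\IH^*_c$ and $\IH^*$, which gives the stated equivalence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:supports}]
Write $M=M_{\Dol}(C,G)$ and $K=Rh_*\IC_M$. The Hitchin morphism is proper \cite{Faltings}, so the map of Theorem~\ref{thm:main} is, up to shift, the forgetful map $H^*_c(\mathcal A,K)\to H^*(\mathcal A,K)$. This map respects direct sums, and it is an isomorphism on any summand with finite support. Such a summand must therefore be zero. By the decomposition theorem, the perverse cohomology sheaves of $K$ are semisimple and their shifts are summands of $K$. None of their simple constituents is supported at $0$, so they are intermediate extensions from $\mathcal A\smallsetminus\{0\}$.

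Finally, the kernel of $\IH^*(M)\to\IH^*(M\smallsetminus\Lambda)$ is the image of intersection cohomology with supports in $\Lambda$. Since $\Lambda$ is compact, this image is contained in the image of $\IH^*_c(M)$, which is zero.
\end{proof}

\begin{thebibliography}{HMMS22}

\bibitem[BB73]{BB}
A.~Bia{\l}ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. (2) \textbf{98} (1973), 480--497.

\bibitem[dCHM21]{dCHM}
M.~A. de~Cataldo, J.~Heinloth, and L.~Migliorini, \emph{A support theorem for the Hitchin fibration: the case of $GL_n$ and $K_C$}, J. Reine Angew. Math. \textbf{780} (2021), 41--77.

\bibitem[Deo85]{Deodhar}
V.~V. Deodhar, \emph{On some geometric aspects of Bruhat orderings. I}, Invent. Math. \textbf{79} (1985), 499--511.

\bibitem[EK99]{EK}
R.~Earl and F.~Kirwan, \emph{The Pontryagin rings of moduli spaces of arbitrary rank holomorphic bundles over a Riemann surface}, J. London Math. Soc. (2) \textbf{60} (1999), 835--846.

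\bibitem[Fal93]{Faltings}
G.~Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. \textbf{2} (1993), 507--568.

\bibitem[Gol84]{Goldman}
W.~M. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. \textbf{54} (1984), 200--225.

\bibitem[GM83]{GM}
M.~Goresky and R.~MacPherson, \emph{Intersection homology. II}, Invent. Math. \textbf{72} (1983), 77--129.

\bibitem[HL15]{HL}
D.~Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. \textbf{28} (2015), 871--912.

\bibitem[Hau98]{Hausel}
T.~Hausel, \emph{Vanishing of intersection numbers on the moduli space of Higgs bundles}, Adv. Theor. Math. Phys. \textbf{2} (1998), 1011--1040.

\bibitem[Hau07]{Hausel-S}
T.~Hausel, \emph{S-duality in hyperk\"ahler Hodge theory}, arXiv:0709.0504.

\bibitem[HMMS22]{HMMS}
T.~Hausel, A.~Mellit, A.~Minets, and O.~Schiffmann, \emph{$P=W$ via $\mathcal H_2$}, arXiv:2209.05429.

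\bibitem[HRV08]{HRV}
T.~Hausel and F.~Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, with an appendix by N.~M. Katz, Invent. Math. \textbf{174} (2008), 555--624.

\bibitem[Hei16]{Heinloth}
J.~Heinloth, \emph{The intersection form on moduli spaces of twisted $PGL_n$-Higgs bundles vanishes}, Math. Ann. \textbf{365} (2016), 1499--1526.

\bibitem[KK21]{KK}
T.~Kinjo and N.~Koseki, \emph{Cohomological $\chi$-independence for Higgs bundles and Gopakumar--Vafa invariants}, arXiv:2112.10053.

\bibitem[Kir84]{Kirwan}
F.~C. Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Mathematical Notes, vol.~31, Princeton University Press, 1984.

\bibitem[Li93]{Li}
J.~Li, \emph{The space of surface group representations}, Manuscripta Math. \textbf{78} (1993), 223--243.

\bibitem[MM26]{MM}
M.~Mauri and L.~Migliorini, \emph{Hodge-to-singular correspondence for reduced curves}, J. Eur. Math. Soc. \textbf{28} (2026), 2151--2196.

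\bibitem[Mel19]{Mellit}
A.~Mellit, \emph{Cell decompositions of character varieties}, arXiv:1905.10685.

\bibitem[Ric88]{Richardson}
R.~W. Richardson, \emph{Conjugacy classes of $n$-tuples in Lie algebras and algebraic groups}, Duke Math. J. \textbf{57} (1988), 1--35.

\bibitem[Sai90]{Saito}
M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990), 221--333.

\bibitem[Sim90]{Simpson-noncompact}
C.~T. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. \textbf{3} (1990), 713--770.

\bibitem[Sim94]{Simpson}
C.~T. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety. II}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{80} (1994), 5--79.

\bibitem[Ste76]{Steinberg}
R.~Steinberg, \emph{On the desingularization of the unipotent variety}, Invent. Math. \textbf{36} (1976), 209--224.

\bibitem[Su26]{Su}
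T.~Su, \emph{The $P=W$ conjecture for reductive groups}, arXiv:2611.39492.

\end{thebibliography}

\end{document}
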